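\documentclass[a4paper,11pt]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amsthm,amssymb,enumerate,parskip}

\DeclareMathOperator{\vdiv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\pa{\partial}
\def\th{\vartheta}
\def\Ac{\mathcal A}
\def\Uc{\mathcal U}
\def\Wc{\mathcal W}
\def\bt{\mathbf t}
\def\bn{\mathbf n}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[A linear cascade in a rotating shell]{A linear cascade and anomalous dissipation in a rotating spherical shell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

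\begin{abstract}
A linear equation governed by an operator of degree 0 can carry energy from a smooth force to arbitrarily small scales. We prove that this happens for the linearized Navier--Stokes equations in a three-dimensional rotating spherical shell with no-slip walls. For every size of the core we give an explicit band of frequencies in which a generic smooth periodic force dissipates energy at a rate bounded above and below as the viscosity $\nu$ tends to zero, outside a set of frequencies of arbitrarily small measure. On an infinite-dimensional invariant space of forces the rate converges to the inviscid spectral density. The inviscid operator has absolutely continuous spectrum in the band, so the inertial modes of a shell are never complete. When the force is white in time, the energy spectrum is bounded below by a flat spectrum up to the wavenumber $\nu^{-1/3}$. The results hold in every smooth axisymmetric container that has a focusing closed ray away from the axis.
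\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

In a turbulent fluid, energy supplied at large scales is dissipated at a rate that does not vanish with the viscosity. Apolin\'ario, Beck, Chevillard, Gallagher and Grande \cite{ABCGG} showed that much of the accompanying phenomenology can come from a linear equation. Their model moves energy at constant speed in wavenumber space. It turns a smooth random force into a rough Gaussian field, whose power-law spectrum is cut off by viscosity at wavenumbers of order $\nu^{-1/3}$. That transport is put in by hand. It is inspired by rotating and stratified fluids, whose waves obey equations of degree 0 and can be focused by the walls of the container. Our purpose is to prove that the equations of a viscous three-dimensional fluid produce such a cascade by themselves.

Let $\Omega\subset\R^3$ be a smooth bounded domain, invariant under rotations about the vertical axis. The main example is the shell $\Omega_\eta=\{\eta<|x|<1\}$. Small motions of a fluid that rotates with $\Omega$ are described, in the rotating frame, by
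\begin{equation}\label{eq:main}
\begin{cases}
\pa_tu+e_z\times u+\nabla p=\nu\Delta u+F,\qquad \vdiv u=0&\text{in }\Omega,\\
u=0&\text{on }\pa\Omega.
\end{cases}
\end{equation}
If $F=e^{-i\lambda t}f(x)$, every solution converges to a periodic one, $e^{-i\lambda t}u_\nu(x)$, which dissipates energy at the rate
\[
D_\nu(f,\lambda):=\nu\int_\Omega|\nabla u_\nu|^2\,dx.
\]
The question is whether this rate stays of order one as $\nu\to0$. In a shell it is a basic question in the theory of tides in planets and stars, where $\nu$ is extremely small \cite{OL}.

The inviscid problem is governed by the Poincar\'e operator $A$, which is bounded and self-adjoint. Its eigenfunctions are the inertial modes. They are complete in an ellipsoid \cite{BR,CV}. Stewartson and Rickard \cite{SR} gave formal evidence that the situation is different in a shell. The reason is that rays converge to closed orbits, the wave attractors of Maas and Lam \cite{ML}, which were studied in shells by Rieutord, Georgeot and Valdettaro \cite{RGV}. Ogilvie \cite{O05} showed by formal asymptotics in a planar model that an attractor dissipates at a rate independent of $\nu$. Computations in shells support this picture \cite{RV,HFRL}.

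The rigorous theory of attractors starts on closed manifolds, with Colin de Verdi\`ere and Saint-Raymond \cite{CSR}, followed by \cite{DZ,CdV}. Galkowski and Zworski \cite{GZ} studied viscous eigenvalues of analytic operators on tori. Dyatlov, Wang and Zworski \cite{DWZ} treated inviscid waves in planar tanks, and Li \cite{Li} allowed corners. We also recall recent work of J\'ez\'equel and Wang on viscosity in analytic planar tanks. Earlier evidence of continuous spectrum in special domains goes back to Ralston \cite{Ral} and Troitskaya \cite{Tr}. The modern results rely on global hypotheses on the rays. In a shell, rays graze the core and cross the axis, and to our knowledge neither the persistence of dissipation nor the incompleteness of the inertial modes has been proved there.

\subsection{Main results}

For $0<\eta<1$, let $I_\eta$ be the set of $\lambda\in(0,\frac12)$ such that
\begin{equation}\label{eq:band}
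\frac{1-\lambda^2}{(1-4\lambda^2)^2}+\frac{\lambda^2}{(3-4\lambda^2)^2}<\frac1{\eta^2}<\frac1{(1-4\lambda^2)^2}.
\end{equation}
This is a non-empty open interval, with left endpoint $\frac12\sqrt{1-\eta}$. We write $X$ for the space of complex divergence-free $L^2$ fields that are tangent to $\pa\Omega$.

\begin{thm}\label{thm:intro}
Let $\Omega=\Omega_\eta$ with $0<\eta<1$, and let $J\subset I_\eta$ be a compact interval.
\begin{enumerate}[(i)]
\item Every $f$ in a dense $G_\delta$ subset of $X\cap C^\infty(\overline\Omega)$ has the following property. For each $\varepsilon>0$ there are $c,\nu_0>0$ such that, whenever $\nu<\nu_0$,
\[
c\le D_\nu(f,\lambda)\le 1/c
\]
for all $\lambda\in J$ outside a set of measure at most $\varepsilon$.
\item For every $\lambda\in J$ and every azimuthal number $m\in\Z$, there is a smooth force $g$ with that azimuthal number, independent of $\nu$, such that $D_\nu(g,\lambda)=1+O(\nu^{1/12})$.
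\item On an invariant subspace $X_+\subset X$, the operator $A$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(J;\ell^2)$. In particular the inertial modes are not complete. For $f\in X_+$, the function $D_\nu(f,\cdot)$ converges in $L^1(\R)$ to $\pi$ times the density of the spectral measure of $f$.
\item Let $F=\sum_i\sigma_i(x)\dot\beta_i(t)$, where the $\beta_i$ are independent Brownian motions and the real fields $\sigma_i$ span a dense subspace of $X$, with $\sum\norm{\sigma_i}^2<\infty$. There are $\zeta\in C_c^\infty(\Omega)$ and $c,\Lambda,k_*>0$ such that the stationary solution of \eqref{eq:main} satisfies
\[
\E\int_{k/\Lambda\le|\xi|\le\Lambda k}\big|\widehat{\zeta u}(t,\xi)\big|^2d\xi\ \ge\ c\,k\qquad\text{for }k_*\le k\le\nu^{-1/3}.
\]
\end{enumerate}
\end{thm}

The same statements hold in any container that has an attractor in the sense of Definition \ref{def:band}. Theorem \ref{thm:general} gives a more precise form of (i), valid for every force.

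\begin{rk}
In any container, $\pi^{-1}D_\nu(f,\lambda)\,d\lambda$ converges weakly to the spectral measure of $f$, by \eqref{eq:TK} below. Frequency averages of the dissipation therefore always have a limit; compare \cite{O13}. In a ball the spectral measure is atomic, so $D_\nu(f,\cdot)\to0$ in measure for every $f$. By (i), an arbitrarily small core changes this.
\end{rk}

\begin{rk}
The $\sigma_i$ may be chosen so that $F$ is $C^\infty$ in space. The lower bound in (iv) has the flat spectrum and the viscous cutoff of the model of \cite{ABCGG} with $d=1$ and Hurst parameter $-1/2$. Section \ref{sec:heur} explains why.
\end{rk}

\begin{rk}
We do not prove that $D_\nu(f,\lambda)$ converges for every force. The exceptional set in (i) may depend on $\nu$, and we do not decide whether a given tidal force is generic. These questions involve the rays that stay away from the attractor, about which we assume and prove nothing.
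\end{rk}

The proof has two parts. We first construct approximate viscous solutions near one closed ray. Their leading profile is the shear layer of Moore and Saffman \cite{MS}, carried around the attractor as in the formal works \cite{O05,HFRL}. The walls are handled by Kato's corrector \cite{Kato}. The second part passes from these special solutions to arbitrary forces. It uses a wave operator in the spirit of Cook \cite{Cook}, and then causality together with Jensen's inequality. This last argument takes the place of a global analysis of the rays.

\subsection{Outline}

Section \ref{sec:rays} exhibits an attractor in every shell. Section \ref{sec:heur} describes the cascade formally and lists the points that require proof. Section \ref{sec:beams} contains the construction of the approximate solutions. In Section \ref{sec:results} we treat arbitrary forces and complete the proof of Theorem \ref{thm:intro}.

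\subsection{Notation}

We use cylindrical coordinates $(r,\phi,z)$. A field has {\bf azimuthal number} $m$ if its cylindrical components are proportional to $e^{im\phi}$. The outer unit normal is $N$. The $L^2(\Omega)$ norm and scalar product are $\norm\cdot$ and $\langle\cdot,\cdot\rangle$. We give $X^1=X\cap H_0^1$ the norm $\norm{\nabla\cdot}$ and call its dual $X^{-1}$. With $\P$ the orthogonal projection onto $X$ and $Ru=e_z\times u$, we set
\[
A=-i\,\P R,\qquad L_\nu=iA-\nu\P\Delta,\qquad u_\nu(\lambda)=(L_\nu-i\lambda)^{-1}f=\int_0^\infty e^{i\lambda t}e^{-tL_\nu}f\,dt .
\]
The energy identity reads
\begin{equation}\label{eq:energy}
2\nu\int_0^t\norm{\nabla e^{-sL_\nu}f}^2ds=\norm f^2-\norm{e^{-tL_\nu}f}^2 .
\end{equation}
By the Plancherel theorem, $(\Uc_\nu f)(\lambda):=\sqrt{\nu/\pi}\,\nabla u_\nu(\lambda)$ therefore defines an {\bf isometry} from $X$ into $L^2(\R;L^2(\Omega))$. In other words,
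\begin{equation}\label{eq:sumrule}
\int_\R D_\nu(f,\lambda)\,d\lambda=\pi\norm f^2 .
\end{equation}
Since $A$ is bounded and $L_\nu f\to iAf$ on the domain of the Stokes operator, the Trotter--Kato theorem gives
\begin{equation}\label{eq:TK}
e^{-tL_\nu}f\to e^{-itA}f\quad\text{in $X$ as $\nu\to0$, for all $f\in X$ and $t\ge0$.}
\end{equation}

\section{Closed rays in a spherical shell}\label{sec:rays}

Write $\lambda=\sin\th$ with $0<\th<\pi/2$. Rays of frequency $\lambda$ make the angle $\th$ with the axis. We draw them in the meridional half-plane, with coordinates $(r,z)$.

\begin{defn}\label{def:band}
A compact interval $J\subset(0,1)$ is an \emph{attractor band} if, for $\lambda$ near $J$, there is a closed polygon $\Gamma_\lambda\subset\{r>0\}$ with the following properties. Its vertices $x_j=x_{j+n}$ lie on $\pa\Omega$ and depend smoothly on $\lambda$.
\begin{enumerate}[(a)]
\item The edge from $x_j$ to $x_{j+1}$ has length $\ell_j$ and direction $\bt_j=(\pm\sin\th,\pm\cos\th)$. It lies in $\Omega$ except for its ends, where it is transversal to $\pa\Omega$. Among the $n$ edges, any two parallel ones are disjoint.
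\item Define $k_0=1$ and $k_j\,|\bt_j\cdot N(x_j)|=k_{j-1}\,|\bt_{j-1}\cdot N(x_j)|$. Then $\mu:=k_n>1$.
\end{enumerate}
\end{defn}

The index $j\ge0$ counts edges along the ray, lap after lap. We have $k_{j+n}=\mu k_j$, so $k_j$ grows geometrically. The orbit in the next proposition is an equatorial attractor of the kind found in \cite{RGV}.

\begin{prop}\label{prop:shell}
Every compact interval in $I_\eta$ is an attractor band for $\Omega_\eta$.
\end{prop}

\begin{proof}
Let $\lambda\in I_\eta$, so that $\th<\pi/6$. The function
\[
\beta\mapsto\frac{\cos^2\beta}{(1-4\lambda^2)^2}+\frac{\sin^2\beta}{(3-4\lambda^2)^2}
\]
has negative derivative on $(0,\pi/2)$. By \eqref{eq:band} it equals $\eta^{-2}$ at a unique $\beta\in(0,\th)$, which is smooth in $\lambda$. Define $\alpha\in(0,\beta)$ by
\[
\eta\cos\beta=(1-4\lambda^2)\cos\alpha,\qquad\eta\sin\beta=(3-4\lambda^2)\sin\alpha .
\]
Identify $(r,z)$ with $r+iz$ and put
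\[
x_0=\eta e^{-i\beta},\quad x_1=e^{i(2\th-\alpha)},\quad x_2=e^{i\alpha},\quad x_3=e^{-i(2\th+\alpha)} .
\]
Since $2\cos2\th=2-4\lambda^2$, we have $x_1+x_3-x_2=x_0$. These points thus form a parallelogram, with sides
\[
x_1-x_0=2\sin(\th+\alpha)\,(\sin\th,\cos\th),\qquad x_3-x_0=2\sin(\th-\alpha)\,(\sin\th,-\cos\th).
\]
Both sides have positive radial component, and positive scalar product with $x_0$ because $\beta<\th$. Hence the parallelogram avoids the axis and meets the core only at $x_0$. It lies in the unit disc by convexity. The ratios $k_j/k_{j-1}$ at $x_1,x_2,x_3,x_0$ are
\[
\frac{\sin(3\th-\alpha)}{\sin(\th-\alpha)},\quad\frac{\sin(\th-\alpha)}{\sin(\th+\alpha)},\quad\frac{\sin(\th+\alpha)}{\sin(3\th+\alpha)},\quad\frac{\sin(\th+\beta)}{\sin(\th-\beta)} .
\]
None of these sines vanishes, which gives transversality. The product is $\mu=\frac{1+a}{1-a}\cdot\frac{1-b}{1+b}$, where $a=\tan\beta/\tan\th$ and $b=\tan\alpha/\tan3\th$. As $0<b<a<1$, we get $\mu>1$.
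\end{proof}

From now on $\Omega$ is any smooth axisymmetric container and $J$ is an attractor band. Constants are uniform in $\lambda\in J$ and in small $\nu$.

\section{Transport in wavenumber space along an attractor: heuristic}\label{sec:heur}

The numbered identities of this section are exact and will be used later. The discussion around them is formal.

\subsection{Waves along one edge}

Let $M=(i\lambda-R)^{-1}$. This matrix acts as $(i\lambda+R)/\cos^2\th$ on horizontal vectors and as $-i/\lambda$ on vertical ones. For any function $p$, the field $V=M\nabla p-\nu M^2\nabla\Delta p$ satisfies
\begin{equation}\label{eq:momentum}
(-i\lambda+R-\nu\Delta)V+\nabla p=\nu^2M^2\nabla\Delta^2p .
\end{equation}
It remains to make $V$ divergence free and tangent to the boundary.

For an edge with direction $\bt_j=(\epsilon\sin\th,\epsilon'\cos\th)$, put $\bn_j=(-\epsilon\cos\th,\epsilon'\sin\th)$ and use the coordinates $x=x_j+s\bt_j+y\bn_j$. Then
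\begin{equation}\label{eq:polar}
M\bn_j=-\frac{i\bt_j+\epsilon e_\phi}{\cos\th},\qquad\bn_j\cdot M^2\bn_j=-\frac2{\cos^2\th}.
\end{equation}
For $p=r^{-1/2}e^{im\phi}P(s,y)$ one finds, with constants $c_1,c_2$,
\begin{equation}\label{eq:div}
\vdiv M\nabla p=\frac{i(\lambda^2\Delta-\pa_z^2)p}{\lambda\cos^2\th}
=\frac{e^{im\phi}}{\sqrt r}\Big(-\frac{2i}{\cos\th}\pa_s\pa_y+c_1\pa_s^2+\frac{c_2}{r^2}\Big)P .
\end{equation}
Suppose that $P$ oscillates in $y$ at a large wavenumber $k$, with $\nu k^3$ of order one. By \eqref{eq:polar} and \eqref{eq:div}, the terms of order $k$ in $\vdiv V$ cancel if
\begin{equation}\label{eq:airy}
i\cos\th\,\pa_sP=\nu\,\pa_y^3P .
\end{equation}
The amplitude at wavenumber $k>0$ thus decays like $\exp(-\nu k^3s/\cos\th)$.

\subsection{Reflections and the cascade}

Two consecutive edges are not parallel, so the product $\epsilon\epsilon'$ changes sign at each vertex. So does $\bt\cdot N$. Since $\bn_j=\epsilon\epsilon'\bt_j^\perp$, we have at $x_j$, for $T$ the meridional tangent to $\pa\Omega$,
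\begin{equation}\label{eq:refl}
k_j\,\bt_j\cdot N=-k_{j-1}\,\bt_{j-1}\cdot N,\qquad k_j\,\bn_j\cdot T=k_{j-1}\,\bn_{j-1}\cdot T .
\end{equation}
An incoming profile $P=a(k_{j-1}y)$ is therefore reflected, to leading order, into $a(k_jy)$. Each lap multiplies the wavenumber by $\mu$. The group velocity is $\cos\th/k$, so a lap takes a time proportional to $k$. On average the wavenumber grows linearly in time, and the amplitude obeys
\[
\pa_t\widehat u+c\,\pa_k\widehat u+\nu k^2\widehat u=0 .
\]
This is the transport equation of \cite{ABCGG}. Whatever energy enters the attractor is dissipated at $k\sim\nu^{-1/3}$, at a rate that does not involve $\nu$.

\subsection{What has to be justified}

\begin{enumerate}
\item {\it Infinitely many reflections.} Their errors must add up to a smooth force that does not depend on $\nu$.
\item {\it No-slip walls.} They create boundary layers, whose dissipation must be negligible.
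\item {\it Other forces.} A general force excites every ray. Viscosity could send part of that energy to the attractor at late times, where it might interfere destructively with the energy that arrived directly.
\end{enumerate}

\section{Viscous waves on an attractor: construction}\label{sec:beams}

A \emph{channel} is a pair $\gamma=(m,h)$ with $m\in\Z$ and $h\in C_c^\infty(0,1)$.

\begin{prop}\label{prop:quasi}
For each channel $\gamma$ there are forces $g^\gamma_\lambda\in X$ of azimuthal number $m$, smooth in $(\lambda,x)\in J\times\overline\Omega$, and fields $w^\gamma_\nu(\lambda)\in X^1$, measurable in $\lambda$, with the following properties, uniformly in $\lambda\in J$.
\begin{enumerate}[(a)]
\item $\norm{(L_\nu-i\lambda)w_\nu^\gamma-g_\lambda^\gamma}_{X^{-1}}\le C\nu^{1/2+1/12}$.
\item $\nu\langle\nabla w_\nu^\gamma,\nabla w_\nu^{\gamma'}\rangle=\delta_{mm'}\int_0^1h\overline{h'}+O(\nu^{1/12})$ for $\gamma'=(m',h')$.
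\item For $f\in X\cap C_c^\infty(\Omega)$, the product $\langle f,w_\nu^\gamma\rangle$ converges as $\nu\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
We put $K=\nu^{-1/3}$ and $\tau_j=\nu k_j^3$. The basic profile is
\begin{equation}\label{eq:profile}
a(Y)=\int e^{i\kappa Y}\widehat a(\kappa)\,d\kappa,\qquad
\widehat a(\kappa)=\frac{\sqrt{\cos\th}}{2\pi\kappa\sqrt{\log\mu}}\,h\Big(\frac{\log\kappa}{\log\mu}\Big).
\end{equation}
The support of $\widehat a$ is a compact subset of $(1,\mu)$.

{\bf Step 1: beams.} Around each edge take the rectangle $-s_0<s<\ell_j+s_0$, $|y|<y_0$. Choose $s_0$ small, and then $y_0$. The rectangle then avoids the axis, and its short sides lie outside $\overline\Omega$. It meets $\pa\Omega$ in two arcs, on each of which $y$ is a coordinate. Let $\chi\in C_c^\infty(-y_0,y_0)$ equal $1$ near $0$.

Let $\Ac$ be the space of functions $\int e^{i\kappa Y}\widehat F(s,\kappa)\,d\kappa$, where $\widehat F$ is smooth and $\kappa$ stays in the support of $\widehat a$. It is stable under $\pa_s$, $\pa_Y$, $\pa_Y^{-1}$, and multiplication by $Y$ or by smooth functions of $s$. Bounds in $\Ac$ mean bounds on each derivative of $\widehat F$.

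A \emph{beam of size $\theta$} on edge $j$ is a function $e^{im\phi}F(s,y,k_jy)$ on $\overline\Omega$, supported in the rectangle, such that every derivative of $F(s,y,Y)$ is $O(\theta(1+|Y|)^{-L})$ for all $L$. For vectors this applies to the cylindrical components. Such a beam satisfies
\begin{equation}\label{eq:beamnorm}
\norm\cdot_{H^l(\Omega)}+\norm\cdot_{H^l(\pa\Omega)}\le C_l\,\theta\,k_j^{\,l-1/2}\qquad(l\ge0).
\end{equation}
We call it \emph{oscillating} if $F=\chi(y)F_0(s,Y)+k_j^{-1}F_1$, where $F_0=O(\theta)$ in $\Ac$ and $F_1$ has size $\theta$. The same words are used for functions on a boundary arc near $x_j$, where the variable $s$ is absent. By Taylor's formula, multiplying an element of $\Ac$ by a smooth coefficient and by $\chi$ gives an oscillating beam, with an oscillating trace. Terms in which $\chi$ is differentiated have size $O(k_j^{-\infty})$.

{\bf Step 2: an inviscid solution with smooth errors.} We look for formal series
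\[
p_j=r^{-1/2}e^{im\phi}\sum_{l\ge0}k_j^{-l}a_{j,l}(s,k_jy),\qquad a_{j,l}=a_{j+n,l}\in\Ac,\qquad a_{j,0}=a .
\]
Insert this in \eqref{eq:div}, set $y=Y/k_j$, and expand $r^{-2}$. The coefficient of $k_j^{1-l}$ vanishes when
\begin{equation}\label{eq:hier1}
\pa_s\pa_Ya_{j,l}=E_{j,l}.
\end{equation}
Next consider the arc near $x_j$, with coordinate $Y=k_jy$ from edge $j$. By \eqref{eq:refl}, the corresponding variable of edge $j-1$ is $Y+O(Y^2/k_j)$. The two variables $s$ are within $O(Y/k_j)$ of $0$ and $\ell_{j-1}$. All three have expansions in $1/k_j$ with coefficients polynomial in $Y$. By \eqref{eq:polar} and \eqref{eq:refl}, the coefficient of $k_j^{1-l}$ in $N\cdot M\nabla(p_{j-1}+p_j)$ vanishes when
\begin{equation}\label{eq:hier2}
\pa_Y\big[a_{j,l}(0,Y)-(k_j/k_{j-1})^l\,a_{j-1,l}(\ell_{j-1},Y)\big]=E'_{j,l}.
\end{equation}
The right-hand sides of \eqref{eq:hier1} and \eqref{eq:hier2} belong to $\Ac$. They involve only the terms of order less than $l$, are periodic in $j$, and vanish for $l=0$.

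The choice $a_{j,0}=a$ solves both equations for $l=0$. For $l\ge1$, integrating once around the polygon gives $a_{n,l}(0,\cdot)=\mu^la_{0,l}(0,\cdot)+E$ with $E\in\Ac$ known. Since $\mu^l\ne1$, there is a unique periodic solution. It is smooth in $\lambda$.

We now redefine $p_j$ by multiplying by $\chi(y)$ and keeping the terms $l\le l(j)$, where $l(j)\to\infty$ slowly enough, as in Borel's lemma. Put $U_j=M\nabla p_j$ and $U_{-1}=0$. Then
\[
d_j=\vdiv U_j,\qquad b_j=N\cdot(U_{j-1}+U_j)\quad\text{on the arc near }x_j
\]
are beams of size $O(k_j^{-\infty})$. So are their $\lambda$-derivatives, because each derivative costs at most a factor $Ck_j$. Hence
\[
d=\sum_{j\ge0}d_j\in C^\infty(J\times\overline\Omega),\qquad b=\sum_{j\ge0}b_j\in C^\infty(J\times\pa\Omega).
\]

{\bf Step 3: viscous beams.} Define
\[
\Theta_j(s)=\frac\nu{\cos\th}\Big(\sum_{i<j}k_i^3\ell_i+k_j^3s\Big),\qquad
a_j^\nu(s,Y)=\int e^{i\kappa Y-\kappa^3\Theta_j(s)}\,\widehat a(\kappa)\,d\kappa,
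\]
\[
p_j^\nu=r^{-1/2}e^{im\phi}\chi(y)\,a_j^\nu(s,k_jy),\qquad V_j^\nu=M\nabla p_j^\nu-\nu M^2\nabla\Delta p_j^\nu .
\]
If $s_0$ is small, $\Theta_j$ is comparable to $\tau_j$ on the whole rectangle for $j\ge1$. Therefore, in $\Ac$,
\begin{equation}\label{eq:damping}
a_j^\nu-a=O(\tau_j)\quad\text{if }\tau_j\le1,\qquad a_j^\nu=O\big((1+\tau_j)^{-L}\big)\quad\text{for all }L .
\end{equation}
The remainder $C_j=U_j-V_j^0=M\nabla(p_j-p_j^0)$ is an oscillating beam of size $1$. Let $j_\nu$ be the first index with $k_j>K$, and set
\[
U^\nu=\sum_{j\ge0}V_j^\nu+\sum_{j<j_\nu}C_j,\qquad d^\nu=\vdiv U^\nu,\qquad b^\nu=N\cdot U^\nu .
\]
The series converges in $C^\infty(\overline\Omega)$. We claim that
\begin{equation}\label{eq:claim}
\begin{gathered}
d^\nu-d\ \text{ and }\ b^\nu-b\ \text{ are sums over $j$ of oscillating beams}\\
\text{of size }\ \epsilon_j:=\min(\tau_j,\tau_j^{-1}).
\end{gathered}
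\end{equation}
Indeed, $a_j^\nu(s,k_jy)$ solves \eqref{eq:airy}, so $\vdiv V_j^\nu$ has no term of order $k_j$ or higher. Also $a_j^\nu(0,\cdot)=a_{j-1}^\nu(\ell_{j-1},\cdot)$, so by \eqref{eq:refl} the same is true of $N\cdot(V_{j-1}^\nu+V_j^\nu)$ near $x_j$ for $j\ge1$. What remains in either expression is an oscillating beam.

For $j<j_\nu$ the corrections $C_j$ cancel in the difference, and we are left with the contribution of $V^\nu-V^0$. It has size $\tau_j$ by \eqref{eq:damping} and because $\nu k_j^3=\tau_j$. For $j\ge j_\nu$ the viscous terms have size $\tau_j^{-1}$ by \eqref{eq:damping}, while $d_j$ and $b_j$ have size $O(k_j^{-\infty})$. At the single vertex $j=j_\nu$ there is also the term $N\cdot C_{j-1}$. It has size $1$, which is comparable to $\epsilon_j$. This proves \eqref{eq:claim}.

{\bf Step 4: incompressibility.} We have $\int_\Omega d^\nu=\int_{\pa\Omega}b^\nu$. By \eqref{eq:claim}, $d^\nu\to d$ and $b^\nu\to b$ in $L^1$, so $(d,b)$ satisfies the same relation. Let $q^\nu$ and $q$ be the solutions of mean zero of
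\[
\Delta q^\nu=d^\nu,\quad\pa_Nq^\nu=b^\nu,\qquad\qquad\Delta q=d,\quad\pa_Nq=b .
\]
The force in the statement is
\[
g_\lambda^\gamma:=-\P R\nabla q .
\]
It is smooth and does not depend on $\nu$. Elliptic regularity, \eqref{eq:beamnorm} and \eqref{eq:claim} give
\begin{equation}\label{eq:qhigh}
\norm{\nabla q^\nu}_{H^{l+1}(\Omega)}\le CK^l\qquad(l=0,1,2).
\end{equation}
We also need
\begin{equation}\label{eq:qlow}
\norm{q^\nu-q}\le CK^{-7/4}.
\end{equation}
Solve $\Delta\psi=\overline{q^\nu-q}$ with $\pa_N\psi=0$ and mean zero. Then
\[
\norm{q^\nu-q}^2=\int_\Omega(d^\nu-d)\psi-\int_{\pa\Omega}(b^\nu-b)\psi .
\]
The norms of $\psi$ in $L^\infty$, $W^{1,6}(\Omega)$ and $W^{1,4}(\pa\Omega)$ are at most $C\norm\psi_{H^2}\le C\norm{q^\nu-q}$.

Consider an oscillating beam of size $1$. Its part $k_j^{-1}F_1$ is $O(k_j^{-2})$ in $L^1$. In the other part, write $F_0(s,k_jy)=k_j^{-1}\pa_y[(\pa_Y^{-1}F_0)(s,k_jy)]$ and integrate by parts. Since a beam of size $1$ is $O(k_j^{-1/p})$ in $L^p$, H\"older's inequality gives $k_j^{-1-5/6}\norm\psi_{H^2}$ for an interior beam and $k_j^{-1-3/4}\norm\psi_{H^2}$ for a boundary beam. Finally $\sum_j\epsilon_jk_j^{-7/4}\le CK^{-7/4}$, and \eqref{eq:qlow} follows.

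{\bf Step 5: the no-slip condition.} The field $U^\nu-\nabla q^\nu$ is divergence free and its trace $v$ is tangent to $\pa\Omega$. By \eqref{eq:beamnorm}, \eqref{eq:damping} and \eqref{eq:qhigh},
\[
\norm v_{H^l(\pa\Omega)}\le CK^{l+1/2}\qquad(l=0,1,2).
\]
Let $\rho$ be the distance to $\pa\Omega$, and extend $v$ as a constant along normals. Take $\Upsilon\in C_c^\infty([0,1))$ with $\Upsilon(0)=0$ and $\Upsilon'(0)=1$. Kato's corrector
\[
c^\nu=\curl\big[\sqrt\nu\,\Upsilon(\rho/\sqrt\nu)\;v\times\nabla\rho\big]
\]
is divergence free, equals $v$ on $\pa\Omega$, and is supported in $\{\rho<\sqrt\nu\}$. Since $\sqrt\nu K\le1$,
\begin{equation}\label{eq:kato}
\norm{c^\nu}+\sqrt\nu\norm{\nabla c^\nu}\le C\nu^{1/4}K^{1/2}=C\nu^{1/12}.
\end{equation}
We define $w_\nu^\gamma=U^\nu-\nabla q^\nu-c^\nu\in X^1$.

To prove (a), test $(L_\nu-i\lambda)w_\nu^\gamma-g_\lambda^\gamma$ against a unit vector of $X^1$. Gradients do not contribute. We apply \eqref{eq:momentum} to $V_j^\nu$, and note that $(-i\lambda+R)C_j$ is a gradient. For $c^\nu$ we use that the test field is $O(\sqrt\nu)$ in $L^2(\{\rho<\sqrt\nu\})$, by the Poincar\'e inequality. The result is bounded by a constant times
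\[
\nu^2\sum_j\norm{\Delta^2p_j^\nu}+\nu\sum_{j<j_\nu}\norm{\nabla C_j}+\norm{q^\nu-q}+\nu\norm{\nabla^2q^\nu}+\sqrt\nu\norm{c^\nu}+\nu\norm{\nabla c^\nu}.
\]
The first four terms are $O(K^{-5/2})$, $O(K^{-5/2})$, $O(K^{-7/4})$ and $O(K^{-3})$. The last two are controlled by \eqref{eq:kato}. Since $K^{-7/4}=\nu^{1/2+1/12}$, this proves (a).

The same bounds give an estimate that we will use later:
\begin{equation}\label{eq:leading}
\Big\lVert w_\nu^\gamma-\sum_jV_j^\nu\Big\rVert\le C .
\end{equation}

For (c), note that $\langle f,\nabla q^\nu\rangle=0$ and $\langle f,c^\nu\rangle\to0$. The field $V_j^\nu$ is an oscillating beam of size $k_j$, so one integration by parts gives $|\langle f,V_j^\nu\rangle|\le Ck_j^{-1}$. Also $\norm{C_j}\le Ck_j^{-1/2}$. Each term converges as $\nu\to0$, and dominated convergence concludes.

{\bf Step 6: the dissipation.} By \eqref{eq:beamnorm}, \eqref{eq:qhigh} and \eqref{eq:kato},
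\[
\sqrt\nu\,\nabla w_\nu^\gamma=\sum_jS_j+O_{L^2}(\nu^{1/12}),\qquad
S_j=\sqrt\nu\,k_j^2\,\frac{e^{im\phi}}{\sqrt r}\,\chi(y)\,(\pa_Y^2a_j^\nu)(s,k_jy)\,M\bn_j\otimes\bn_j .
\]
Here $\norm{S_j}\le C\theta_j$, where $\theta_j=\tau_j^{1/2}(1+\tau_j)^{-1}$ has a bounded sum. Let $S_j'$ be the terms for $\gamma'$. They are orthogonal to the $S_j$ if $m\ne m'$, so assume $m=m'$.

If $j$ and $j'$ lie on different edges, the two edges are transversal or disjoint. Hence
\[
\langle S_j,S'_{j'}\rangle=O\big(\theta_j\theta_{j'}(k_jk_{j'})^{-1/2}\big).
\]
If they lie on the same edge, we make an error of the same order by dropping $\chi$ and integrating over $0<s<\ell_j$, $y\in\R$. These errors add up to $O(K^{-1})$. The volume element $r\,ds\,dy\,d\phi$ cancels the weights $r^{-1/2}$. Different laps have disjoint frequencies in $y$, because $\widehat a$ is supported in $(1,\mu)$, so only $j=j'$ remains. Finally $|M\bn_j|^2=2/\cos^2\th$ and $d\Theta_j=\nu k_j^3\,ds/\cos\th$, and the ranges of the $\Theta_j$ partition $(0,\infty)$. By the Plancherel theorem the diagonal terms add up to
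\[
\frac{8\pi^2}{\cos\th}\int\!\!\int_0^\infty\kappa^4\,\widehat a\,\overline{\widehat a'}\,e^{-2\kappa^3\Theta}\,d\Theta\,d\kappa
=\frac{4\pi^2}{\cos\th}\int\kappa\,\widehat a\,\overline{\widehat a'}\,d\kappa=\int_0^1h\overline{h'} ,
\]
where $a'$ is the profile of $\gamma'$. This proves (b).
\end{proof}

Set $\omega_\nu^\gamma(\lambda)=\sqrt\nu\,\nabla w_\nu^\gamma(\lambda)$. For $v\in X^1$ we have $\operatorname{Re}\langle(L_\nu-i\lambda)v,v\rangle=\nu\norm{\nabla v}^2$. Thus (a) implies
\begin{equation}\label{eq:stab}
\norm{\sqrt\nu\,\nabla(L_\nu-i\lambda)^{-1}g_\lambda^\gamma-\omega_\nu^\gamma(\lambda)}\le C\nu^{1/12}.
\end{equation}
Together with (b), this proves Theorem \ref{thm:intro}(ii).

\section{Arbitrary forces: results}\label{sec:results}

Fix an orthonormal basis of $L^2(0,1)$ made of functions in $C_c^\infty(0,1)$. We keep only the channels $(m,h)$ with $h$ in this basis, and we index $\ell^2$ by them.

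\begin{thm}\label{thm:general}
Let $J$ be an attractor band for $\Omega$. There is an isometry $\Wc:L^2(J;\ell^2)\to X$ such that $e^{-itA}\Wc=\Wc e^{-it\lambda}$. For $f\in X$ put
\[
\Phi_f(\lambda)=\pi\,|(\Wc^*f)(\lambda)|_{\ell^2}^2\quad\text{on }J,\qquad\Phi_f=0\quad\text{elsewhere.}
\]
\begin{enumerate}[(i)]
\item If $f$ is in the range of $\Wc$, then $D_\nu(f,\cdot)\to\Phi_f$ in $L^1(\R)$.
\item For every $f\in X$, every measurable $E\subset J$ and every $\delta>0$,
\begin{equation}\label{eq:jensen}
\liminf_{\nu\to0}\int_E\log_+\frac{D_\nu(f,\lambda)}\delta\,d\lambda\ \ge\ \int_E\log_+\frac{\Phi_f(\lambda)}\delta\,d\lambda .
\end{equation}
\item We have $\Phi_f>0$ almost everywhere on $J$, for all $f$ in a dense $G_\delta$ subset of $X\cap C^\infty(\overline\Omega)$. The same holds almost surely for $f=\sum\xi_i\sigma_i$, if the $\xi_i$ are independent standard Gaussian variables and the $\sigma_i$ are as in Theorem \ref{thm:intro}(iv).
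\end{enumerate}
\end{thm}

The function $\Phi_f$ measures the flux of energy into the attractor. Inequality \eqref{eq:jensen} controls a geometric mean. Unlike an arithmetic mean, this prevents the dissipation from concentrating on a few resonant frequencies and vanishing at the others.

\subsection{The wave operator}

Let $\varphi=(\varphi_\gamma)$ have finitely many non-zero components, each smooth with compact support in the interior of $J$. Define
\begin{equation}\label{eq:W}
\begin{gathered}
G(t)=\frac1{2\sqrt\pi}\int e^{-i\lambda t}\sum_\gamma\varphi_\gamma(\lambda)g_\lambda^\gamma\,d\lambda,\\
\Wc\varphi=\int_\R e^{isA}G(s)\,ds,\qquad v_\nu(t)=\int_{-\infty}^te^{-(t-s)L_\nu}G(s)\,ds .
\end{gathered}
\end{equation}
The function $G$ decays rapidly in $X$. Multiplying $\varphi$ by $e^{-it\lambda}$ translates $G$, which gives $e^{-itA}\Wc=\Wc e^{-it\lambda}$.

\begin{lem}\label{lem:wave}
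As $\nu\to0$, we have $\Uc_\nu\Wc\varphi-\sum_\gamma\varphi_\gamma\,\omega_\nu^\gamma\to0$ in $L^2(\R;L^2(\Omega))$.
\end{lem}

\begin{proof}
Fix $s$, and compare the two functions
\[
t\mapsto\mathbf 1_{t>s}\,e^{-(t-s)L_\nu}G(s),\qquad t\mapsto\mathbf 1_{t>0}\,e^{-tL_\nu}e^{isA}G(s)
\]
in the norm $(\nu\int\norm{\nabla\cdot}^2dt)^{1/2}$. Before the time $T=\max(s,0)$, each of them tends to zero in this norm, by \eqref{eq:energy} and \eqref{eq:TK}. At time $T$ they have the same limit in $X$. By \eqref{eq:energy}, their difference after $T$ tends to zero as well.

Both norms are at most $\norm{G(s)}$, so we may integrate in $s$ by dominated convergence. Hence $v_\nu(t)-\mathbf 1_{t>0}e^{-tL_\nu}\Wc\varphi\to0$ in the same norm. Now
\[
\int e^{i\lambda t}v_\nu(t)\,dt=\sqrt\pi\sum_\gamma\varphi_\gamma\,(L_\nu-i\lambda)^{-1}g_\lambda^\gamma ,
\]
and we conclude with the Plancherel theorem and \eqref{eq:stab}.
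\end{proof}

The map $\Uc_\nu$ is an isometry, and the $\omega_\nu^\gamma(\lambda)$ are asymptotically orthonormal by Proposition \ref{prop:quasi}(b). The lemma therefore gives $\norm{\Wc\varphi}=\norm\varphi_{L^2(J;\ell^2)}$, and $\Wc$ extends to an isometry. It also gives
\[
D_\nu(\Wc\varphi,\cdot)=\pi\norm{\Uc_\nu\Wc\varphi}^2\to\pi|\varphi|_{\ell^2}^2\quad\text{in }L^1(\R).
\]
By density this holds for all $\varphi\in L^2(J;\ell^2)$. We have proved Theorem \ref{thm:general}(i), and Theorem \ref{thm:intro}(iii) with $X_+$ the range of $\Wc$.

\subsection{Causality and the lower bound}

Late arrivals on the attractor have the form of a Hardy function of the frequency. The next lemma shows that they cannot lower a geometric mean.

\begin{lem}\label{lem:hardy}
Let $Z_\nu$ be bounded in $L^2(\R;\C^d)$ and converge weakly to $Z$. Write $Z_\nu(\lambda)=\int e^{i\lambda s}\check Z_\nu(s)\,ds$, and assume that $\check Z_\nu$ converges strongly in $L^2(-\infty,0)$. Then, for $E$ of finite measure and $\Psi(\cdot)=\log_+(|\cdot|/\delta)$,
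\[
\liminf_{\nu\to0}\int_E\Psi(Z_\nu)\ge\int_E\Psi(Z).
\]
\end{lem}

\begin{proof}
We have $Z_\nu=Z+H_\nu+o_{L^2}(1)$, where $H_\nu=\int_0^\infty e^{i\lambda s}(\check Z_\nu-\check Z)\,ds$. The functions $H_\nu$ are bounded in the Hardy space $H^2$ of the upper half-plane, and tend to zero at each of its points.

The function $\Psi$ is plurisubharmonic and $1/\delta$-Lipschitz, with $\Psi(0)=0$. If $P_y$ is the Poisson kernel, subharmonicity gives
\[
\Psi\big(Z(x)+H_\nu(x+iy)\big)\le\int P_y(x-\lambda)\,\Psi\big(Z(x)+H_\nu(\lambda)\big)\,d\lambda .
\]
Replace $Z(x)$ by $Z(\lambda)$ on the right, integrate over $x\in E$, and let $\nu\to0$. We obtain
\[
\int_E\Psi(Z)\le\liminf_{\nu\to0}\int(P_y*\mathbf 1_E)\,\Psi(Z_\nu)+\frac1\delta\int_E\!\int P_y(x-\lambda)|Z(x)-Z(\lambda)|\,d\lambda\,dx .
\]
As $y\to0$ the last term tends to zero, and $P_y*\mathbf 1_E\to\mathbf 1_E$ in $L^2$. Since $\Psi(Z_\nu)$ is bounded in $L^2$, the lemma follows.
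\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(ii)]
{\bf Step 1.} Fix finitely many channels, and a smooth function $0\le\varphi\le1$ with compact support in the interior of $J$. Define
\[
Z_\nu^\gamma(\lambda)=\varphi(\lambda)\,\big\langle(\Uc_\nu f)(\lambda),\omega_\nu^\gamma(\lambda)\big\rangle .
\]
By Proposition \ref{prop:quasi}(b) and Bessel's inequality, uniformly in $\lambda$,
\begin{equation}\label{eq:bessel}
\pi|Z_\nu(\lambda)|^2\le(1+o(1))\,D_\nu(f,\lambda).
\end{equation}
In particular $\norm{Z_\nu}_{L^2}\le C\norm f$. Since $\Uc_\nu$ is an isometry, Lemma \ref{lem:wave} shows that $Z_\nu^\gamma$ converges weakly to $\varphi\,(\Wc^*f)_\gamma$.

{\bf Step 2.} We check that $\check Z_\nu^\gamma$ converges strongly in $L^2(-\infty,0)$. By the uniform bound we may assume $f\in X\cap C_c^\infty(\Omega)$, since such fields are dense in $X$. Because $iA-i\lambda$ is skew-adjoint,
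\[
2\nu\langle\nabla u_\nu,\nabla w_\nu^\gamma\rangle=\langle f,w_\nu^\gamma\rangle+\langle u_\nu,(L_\nu-i\lambda)w_\nu^\gamma\rangle .
\]
Proposition \ref{prop:quasi}(a) and \eqref{eq:sumrule} then give
\[
2\sqrt\pi\,Z_\nu^\gamma=\varphi\,\langle f,w_\nu^\gamma\rangle+\varphi\,\langle u_\nu,g_\lambda^\gamma\rangle+o_{L^2}(1).
\]
The first term converges in $L^2$ by Proposition \ref{prop:quasi}(c). Let $G$ be given by \eqref{eq:W} for the single component $\varphi$ in the channel $\gamma$. The second term is $\int e^{i\lambda s}\beta_\nu(s)\,ds$, with
\[
\beta_\nu(s)=\frac1{\sqrt\pi}\int_0^\infty\langle e^{-tL_\nu}f,G(t-s)\rangle\,dt .
\]
This converges pointwise by \eqref{eq:TK}. For $s<0$ it is bounded by $\norm f\int_{|s|}^\infty\norm G$, which is square integrable. The strong convergence follows.

{\bf Step 3.} Apply Lemma \ref{lem:hardy}, with $\sqrt{\delta/\pi}$ in place of $\delta$, and use \eqref{eq:bessel}. Then let $\varphi$ increase to $1$ and let the set of channels increase to all of them. Monotone convergence gives \eqref{eq:jensen}.
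\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}(iii)]
Fix one channel and write $Tf=(\Wc^*f)_\gamma$. The operator $T:X\to L^2(J)$ is onto. Since the $\sigma_i$ span a dense subspace, for almost every $\lambda$ some $T\sigma_i(\lambda)$ is not zero. For such $\lambda$ the sum $\sum\xi_iT\sigma_i(\lambda)$ is almost surely non-zero. Fubini's theorem gives the Gaussian statement.

Choosing smooth and rapidly decreasing $\sigma_i$, we obtain a smooth $f_0$ with $Tf_0\ne0$ almost everywhere. For any $f$, the sets $\{T(f+tf_0)=0\}$, $t\in\R$, are then almost disjoint. All but countably many of them are null, which gives density. Finally, the condition $|\{Tf=0\}|<1/i$ is open in $X$ for each integer $i$, so the set is a $G_\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(i)]
Let $\Phi_f>0$ almost everywhere on $J$. Choose $\delta_0<1$ so that $E=\{\Phi_f\ge\delta_0\}$ covers $J$ up to measure $\varepsilon/3$. For $\delta<\delta_0$, let $B_\nu=\{\lambda\in E:D_\nu\le\delta\}$. We have $\log_+(D_\nu/\delta)\le\log(1/\delta)+D_\nu$, and the left side vanishes on $B_\nu$. So \eqref{eq:jensen} and \eqref{eq:sumrule} give
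\[
\limsup_{\nu\to0}|B_\nu|\le\frac{|J|\log(1/\delta_0)+\pi\norm f^2}{\log(1/\delta)} .
\]
Also $|\{D_\nu>1/\delta\}|\le\pi\delta\norm f^2$ by \eqref{eq:sumrule}. Both bounds are less than $\varepsilon/3$ for small $\delta$.
\end{proof}

\subsection{Forces that are white in time}

\begin{proof}[Proof of Theorem \ref{thm:intro}(iv)]
For a bounded operator $B$, the stationary solution satisfies
\[
\E\norm{Bu}^2=\sum_i\int_0^\infty\norm{Be^{-tL_\nu}\sigma_i}^2dt .
\]
Fix $\lambda_0$ in the interior of $J$, and a point of edge $0$ of $\Gamma_{\lambda_0}$ that lies on no other edge. Let $0\le\zeta\le1$ be an axisymmetric cutoff near this point. Let $0\le\psi\le1$ be smooth, supported in $(1/\Lambda,\Lambda)$, and equal to $1$ on $[(\max_J\mu)^{-2},1]$. Put $B_k=\psi(|D|/k)\,\zeta$. By the Cauchy--Schwarz inequality it suffices to find one finite complex combination $f$ of the $\sigma_i$ such that
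\begin{equation}\label{eq:goal}
\int_0^\infty\norm{B_ke^{-tL_\nu}f}^2dt\ge ck\qquad\text{for }k_*\le k\le K .
\end{equation}

{\bf Step 1.} Take one channel, with $m=0$, and let $Q(\lambda)=B_k\sum_jV_j^\nu$. For $\lambda$ near $\lambda_0$ and $k_*\le k\le K$, we claim that
\begin{equation}\label{eq:Q}
ck\le\norm Q^2\le Ck,\qquad\norm{\pa_\lambda Q}^2\le Ck^3 .
\end{equation}
On the support of $\zeta$, the beams of the other edges are $O(k_j^{-\infty})$. Each beam on edge $0$ is an integral over $\kappa$ of $k_je^{ik_j\kappa y}$ times a smooth amplitude, and $|\nabla y|=1$. By non-stationary phase, the laps for which $k_j/k$ is outside a fixed compact subset of $(0,\infty)$ contribute $O(1)$ in total, to $Q$ and to $\pa_\lambda Q$.

A bounded number of laps remain. The upper bounds follow from \eqref{eq:beamnorm}, since $\pa_\lambda$ costs a factor $Ck_j$. On these laps $\psi(|D|/k)$ acts as multiplication by $\psi(k_j\kappa/k)$, up to an error $O(1)$ in $L^2$. They have disjoint frequencies in $y$, so they are orthogonal to leading order. One of them has $[k_j,\mu k_j]\subset[k/\mu^2,k]$, and $\Theta_j=O(1)$ on it because $k\le K$. This lap gives the lower bound.

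{\bf Step 2.} Let $\varphi\neq0$ be smooth and supported near $\lambda_0$, and define $G$, $\Wc\varphi$ and $v_\nu$ by \eqref{eq:W}. For a function $F$ of $\lambda$, write
\[
F^\sharp(t)=\frac1{2\sqrt\pi}\int e^{-i\lambda t}\varphi F\,d\lambda .
\]
By \eqref{eq:Q} and the Plancherel theorem, $\int\lVert Q^\sharp\rVert^2dt\ge ck$ and $\int t^2\lVert Q^\sharp\rVert^2dt\le Ck^3$. A fixed part of the first integral therefore comes from $|t|\le C_1k$. By \eqref{eq:leading}, for large $k$,
\[
\int_{|t|\le C_1k}\norm{B_kw_\nu^\sharp(t)}^2dt\ge c_1k .
\]
The difference $w_\nu^\sharp-v_\nu$ belongs to $L^2(\R;X^1)$. By Proposition \ref{prop:quasi}(a), it solves \eqref{eq:main} with a force that is $O(\nu^{1/2+1/12})$ in $L^2(\R;X^{-1})$. The energy estimate gives $\sup_t\lVert w_\nu^\sharp(t)-v_\nu(t)\rVert\le C\nu^{1/12}$.

{\bf Step 3.} Given $\varepsilon>0$, choose $T$ with $\int_{|s|>T}\norm G\le\varepsilon$. Choose a finite combination $f$ of the $\sigma_i$ with $\norm{f-\Wc\varphi}\le\varepsilon$. Then $\norm{v_\nu(t)}\le\varepsilon$ for $t\le-T$, and $v_\nu$ is bounded at all times.

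By \eqref{eq:TK}, for small $\nu$ we have $\lVert v_\nu(T)-e^{-TL_\nu}f\rVert\le3\varepsilon$. The semigroup is contractive, so $\lVert v_\nu(t)-e^{-tL_\nu}f\rVert\le4\varepsilon$ for all $t\ge T$. Altogether,
\[
\int_0^{C_1k}\norm{B_ke^{-tL_\nu}f}^2dt\ge\frac{c_1}2k-C(\varepsilon^2+\nu^{1/6})\,k-CT .
\]
Fix $\varepsilon$ small, and then $k_*$ large. The condition $k_*\le\nu^{-1/3}$ makes $\nu$ small, and \eqref{eq:goal} follows.
\end{proof}

\end{document}
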